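\documentclass[11pt,twoside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Toric towers and the topology of real algebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary: 14P25; secondary: 14P15, 14P20, 14M25, 57R90}
\keywords{real algebraic set, Nash set, analytic set, Euler space, bordism}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\m}{\mathfrak{m}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}

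\begin{document}

\begin{abstract}
We prove that every compact real analytic space is homeomorphic to a real algebraic set, that every compact Nash set is semialgebraically homeomorphic to a real algebraic set, and that every real algebraic set is semialgebraically homeomorphic to one defined over $\Q$. There is no restriction on the dimension or on the singularities.

The proofs give a description of compact real algebraic sets in terms of differential topology. Up to homeomorphism they are exactly the toric towers, a class of spaces glued from smooth submanifolds of toric varieties.
\end{abstract}

\maketitle

\section{Introduction}

We show that five classes of compact spaces coincide up to homeomorphism: real algebraic sets defined over $\Q$, real algebraic sets, arc-symmetric semialgebraic sets, real analytic sets, and toric towers. The last class is defined below by conditions on smooth manifolds. By an analytic set we always mean the zero set of finitely many analytic functions on an open subset of $\R^n$. Every compact real analytic space is homeomorphic to such a set~\cite{ABT}.

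For compact arc-symmetric sets, and hence for compact Nash sets, the homeomorphism to an algebraic set is semialgebraic. This proves a conjecture of Ghiloni and Tancredi~\cite{GT}. Compact Nash and analytic sets were known to have algebraic models in dimension at most three and in the case of isolated singularities~\cite{AK}; further special cases are in~\cite{GT}, and germs are treated in~\cite{Mos}. We also obtain equations over $\Q$ for every real algebraic set, compact or not. This solves the real case of a problem of Parusi\'nski~\cite[Open problem~1]{Par}. Real algebraic coefficients were known to suffice~\cite{PR}, and rational ones when the singularities are isolated~\cite{GS}.

These questions go back to Sullivan's theorem that all links in a real analytic space have even Euler characteristic~\cite{Sul}. Akin~\cite{Akin} and Weber~\cite{Web} took this condition as the definition of a class of polyhedra and of stratifolds, respectively, and computed the resulting bordism theories. By attaching a cone, Weber shows that a closed Euler stratifold is bordant to a point or to the empty set~\cite[Lemma~3.2]{Web}, and she asks what happens under other restrictions on the singularities. From dimension three on, algebraic and Nash sets satisfy many restrictions beyond Sullivan's~\cite{AK,MP}, so that even Euler characteristic no longer permits a cone. Nevertheless, every compact Nash set turns out to be cobordant to a point in the sense of~\cite{GT}.

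Toric towers are modelled on the resolution towers of Akbulut and King~\cite{AK}. In their program a space is glued from closed manifolds, which are then made algebraic. This requires the gluing maps to be submersive on strata, and such towers were not known to exist beyond dimension three; see~\cite[\S3]{Akb} and~\cite[\S1]{GT}. A second difficulty is that a homology class of a manifold may be algebraic in no nonsingular model~\cite{BD}. We deal with both at once. A family of polynomials closed under differentiation gives a submersive tower, and the Stiefel--Whitney classes of its pieces are dual to sums of boundary strata. If the strata are made algebraic in order of dimension, every bordism obstruction therefore vanishes by the time it is met.

Several tools are borrowed. The families of polynomials are a version of the stratifying families of~\cite[\S9.1]{BCR}, and the compactifications are the sch\"on compactifications of Tevelev~\cite{Tev}. The approximation and blowing down procedures follow~\cite{AK}, with versions over $\Q$ in~\cite{GS,Sav}. The passage from analytic to Nash sets uses Popescu's theorem in the manner of~\cite{CRS}. Our homeomorphisms are not ambient, and the description by toric towers is global: it does not provide a list of local invariants.

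\section{Toric towers}\label{sec:towers}

For manifolds and their maps, \emph{smooth} means either $C^\infty$ or Nash, with one meaning fixed throughout a statement. Manifolds have pure dimension, and homology has coefficients in $\Z/2$.

A \emph{toric manifold} $\Theta$ is the real locus of a nonsingular projective toric variety~\cite{Ful}. We write $\Theta_\sigma$ for the orbit closure belonging to a cone $\sigma$. For a ray $\rho$ this is a hypersurface, and the line bundles of integer combinations of these hypersurfaces are called \emph{toric}. Fix a finite set $P$. For $I\subseteq P$ let $\T_I\cong(\R^*)^I$ be the set of points of $\R^P$ whose nonzero coordinates are those indexed by $I$.

\begin{Def}
A \emph{fan system} consists of nonsingular projective fans $\Sigma_I$ in $\R^I$, for all $I\subseteq P$, such that
\begin{itemize}
\item $\Sigma_I$ refines the subdivision by the hyperplanes $a_i=0$ and $a_i=a_j$,
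\item for $J\subseteq I$ the projection $\R^I\to\R^J$ maps each cone of $\Sigma_I$ into a cone of $\Sigma_J$.
\end{itemize}
\end{Def}

By induction on $|I|$, there is a fan system refining any given complete rational fans. It yields toric manifolds $\Theta_I\supseteq\T_I$, maps $\pi_I\colon\Theta_I\to(\R\PP^1)^I$, and projections $p_{IJ}\colon\Theta_I\to\Theta_J$ compatible with composition. We write $p$ for $p_{IJ}$ when no confusion can arise.

Call a cone \emph{positive} if it lies in $\R_{\geq0}^I$. The orbits of the positive cones make up $\pi_I^{-1}(\R^I)$, and we regard $\R^I$ as a subspace of $\R^P$. For a positive ray $\rho$ let $J(\rho)\subsetneq I$ be the set of coordinates that vanish on $\rho$. On $\Theta_\rho$ we have $\pi_I=\pi_Jp_{IJ}$ with $J=J(\rho)$.

\begin{Lem}\label{nested}
Let $\sigma\in\Sigma_I$ be positive. The sets $J(\rho)$ of its rays are totally ordered by inclusion. If $J'=J(\rho')\subsetneq J=J(\rho)$ for two of them, then $p_{IJ}(\Theta_{\rho'})\subseteq\Theta_{\rho''}$ for a positive ray $\rho''\in\Sigma_J$ with $J(\rho'')=J'$.
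\end{Lem}

\begin{proof}
The coordinates are ordered in a fixed way on $\sigma$, and each $J(\rho)$ is an initial segment. The image of a generator of $\rho'$ in $\R^J$ is nonzero and lies in the relative interior of a positive cone of $\Sigma_J$. So $J'$ is the intersection of the sets $J(\rho'')$ over the rays of that cone. By the first assertion it is one of them.
\end{proof}

The Lie algebra $\R^I$ of $\T_I$ acts on $\Theta_I$ by vector fields. For a submanifold $M$ transverse to all orbits and $x\in M$ we put
\[
\Lambda_xM=\{\xi\in\R^I \mid \xi\cdot x\in T_xM\}.
\]
These spaces have dimension $\dim M$ and form the logarithmic tangent bundle of $M$.

\begin{Def}\label{deftower}
A compact set $X\subseteq\R^P$ is a \emph{toric tower} if, for some fan system, the closures $M_I$ of $X\cap\T_I$ in $\Theta_I$ have the following properties.
\begin{enumerate}
\item[(T1)] $M_I$ is a smooth submanifold transverse to all orbits.
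\item[(T2)] For $x\in M_I\cap\Theta_\rho$ and $J=J(\rho)$, the projection $\R^I\to\R^J$ maps $\Lambda_xM_I$ onto $\Lambda_{p(x)}M_J$.
\item[(T3)] The class of $TM_I$ in $KO(M_I)$ is an integer combination of restrictions of toric line bundles.
\end{enumerate}
\end{Def}

To see that (T2) makes sense, note that $M_I$ meets only orbits of positive cones, since $X$ is compact. By (T1), the points in the open orbit of $\Theta_\rho$ are dense in $M_I\cap\Theta_\rho$, and $p$ maps them to $X\cap\T_J$. Hence $p(M_I\cap\Theta_\rho)\subseteq M_J$. By equivariance $\Lambda_xM_I$ is mapped into $\Lambda_{p(x)}M_J$, so (T2) is only a condition on the rank.

Like a stratifold, a toric tower is built by attaching manifolds one after another. The closed manifold $M_I$ is attached by $\pi_I$ along the union $\partial M_I$ of the hypersurfaces $M_I\cap\Theta_\rho$.

\begin{Ex}
The figure eight $x_2^2=x_1^2-x_1^4$ is a toric tower. Here $M_{\{1,2\}}$ is a circle. It meets the hypersurface of the ray $(0,1)$ in two points, which are attached to $M_{\{1\}}=\{\pm1\}$. It also meets the hypersurface of the ray $(1,1)$ in two points, and both are attached to the origin $M_\emptyset$.
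\end{Ex}

A \emph{stratum} of $M_I$ is a connected component $S$ of some $M_I\cap\Theta_\sigma$. It is a closed manifold, and the smaller strata in it form a union $\partial S$ of hypersurfaces in general position. If $\sigma\neq0$, let $J$ be the largest of the sets $J(\rho)$ for $\rho\subseteq\sigma$, and let $\sigma'\in\Sigma_J$ be the smallest cone containing the image of $\sigma$. The \emph{base} of $S$ is the component $B$ of $M_J\cap\Theta_{\sigma'}$ containing $p(S)$. If $\sigma=0$, we put $J=\emptyset$, $\sigma'=0$ and let $B$ be the point $\Theta_\emptyset$. In both cases the group $K=\R_{>0}^{I\setminus J}$ acts on the fibers of $p\colon\Theta_\sigma\to\Theta_{\sigma'}$.

\begin{Lem}\label{submersion}
The set $Y_S=\Theta_\sigma\cap p^{-1}(B)$ is a manifold, the map $S\times K\to Y_S$, $(x,k)\mapsto k\cdot x$, is a submersion, and $\dim S\geq\dim B$.
\end{Lem}

\begin{proof}
The image of $dp$ contains the tangent space of an orbit, and $B$ is transverse to the orbits in $\Theta_{\sigma'}$. So $Y_S$ is a manifold. By equivariance it suffices to check the second claim at $(x,1)$. By (T1), any $v\in T_xY_S$ can be written as $s+\xi\cdot x$ with $s\in T_xS$. Then $dp(\xi\cdot x)$ is tangent to $B$, so $\xi\in\Lambda_xM_I+\R^{I\setminus J}$ by (T2). This proves the claim, since $\Lambda_xM_I\cdot x\subseteq T_xS$. At points of the open orbit of $\Theta_\sigma$ the map $Y_S\to B$ is a submersion. As $K$ preserves its fibers, so is $S\to B$.
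\end{proof}

\section{Toric towers from arc-symmetric sets}\label{sec:existence}

A semialgebraic set $X\subseteq\R^n$ is \emph{arc-symmetric} if it contains every analytic arc $\gamma\colon(-1,1)\to\R^n$ with $\gamma((-1,0))\subseteq X$~\cite{Kur}. Algebraic sets, their connected components and compact Nash sets are examples. The aim of this section is the following theorem.

\begin{Thm}\label{existence}
Every compact arc-symmetric set $X$ is semialgebraically homeomorphic to a Nash toric tower. A given point $x_0\in X$ can be made a component of one of the manifolds $M_I$.
\end{Thm}

By stereographic projection we may assume that $X$ lies in a sphere in $\R^n$. After a linear change of coordinates there are nonempty finite sets $F_m\subseteq\R[x_1,\dots,x_m]$, $1\leq m\leq n$, of polynomials monic of positive degree in $x_m$, with the following properties. Here $P$ denotes their union, and $f'=\partial f/\partial x_m$ for $f\in F_m$.
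\begin{enumerate}
\item[(F1)] If $f\in F_m$ has degree $e>1$ in $x_m$, then $f'/e\in F_m$.
\item[(F2)] The number of distinct complex roots of $\prod_{f\in F_m}f(x,\cdot)$ depends only on which members of $F_1\cup\dots\cup F_{m-1}$ vanish at $x\in\C^{m-1}$.
\item[(F3)] $P$ contains an equation of the sphere, and $X$ and $\{x_0\}$ are unions of sets given by sign conditions on $P$.
\end{enumerate}
Indeed, start with nonconstant polynomials that suffice for (F3). Make them monic in $x_n$ by a generic linear change and scaling, and add derivatives to obtain $F_n$. Then take $x_{n-1}$ and the nonconstant principal subresultant coefficients of $\prod_{F_n}f$ and its derivative, and repeat the procedure in $n-1$ variables. The later changes of coordinates do not affect what has been achieved.

Each $F_m$ has a member of degree one in $x_m$. So $P$ defines a closed embedding $\C^n\subseteq\C^P$, and we regard $X$ as a subset of $\R^P$. Fix $I\subseteq P$. Let $Z^m\subseteq\C^m$ be the set where, among the members of $F_1\cup\dots\cup F_m$, exactly those in $I$ are nonzero. Then $Z=Z^n$ is closed in $(\C^*)^I$. We assume that it is nonempty, and call $m$ \emph{free} if $F_m\subseteq I$.

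By (F2), the roots of $F_m$ form a finite \'etale cover of $Z^{m-1}$, and each $f\in F_m$ vanishes on a union of its components. If $m$ is free, $Z^m$ is the complement of this cover in $Z^{m-1}\times\C$. Otherwise it is a union of components of the cover. Inductively, $Z^m$ is nonsingular, of dimension $d_m$ equal to the number of free indices up to $m$. We put $d=d_n$.

We study $Z$ at infinity using the field $\K$ of complex Puiseux series in $t$, with its nonarchimedean absolute value. Put $\m=\{c\in\K\mid |c|<1\}$, and write $b\approx c$ if $b\in c(1+\m)$. The first lemma is an analog of Thom's lemma, of a kind familiar from cell decomposition in valued fields.

\begin{Lem}\label{thom}
Let $G\subseteq\K[y]$ be a nonempty finite set of monic nonconstant polynomials satisfying \textup{(F1)}. Let $y\in\K$, and let $\delta$ be its distance from the set of their roots.
\begin{enumerate}
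\item If $\delta>0$, then $|f'(y)/f(y)|=1/\delta$ for some $f\in G$.
\item If $y_1\neq y$ and $f(y_1)\approx f(y)$ for all $f\in G$, then $|y_1-y|<\delta$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $D$ be the closed disc about $y$ of positive radius $r\geq\delta$. Choose $f\in G$ of least degree with a root $\eta\in D$. Then $f'$ has no root in $D$, so $f'(y+h)=f'(y)(1+\sum_{k\geq1}c_kh^k)$ with $|c_k|r^k<1$. Nonzero integers have absolute value $1$. Integration thus gives
\[
|f(b)-f(c)|=|f'(y)|\,|b-c|\qquad\text{for }b,c\in D.
\]
In particular $|f(y)|=|f'(y)|\,|y-\eta|$, and $r=\delta$ gives (1). If $|y_1-y|\geq\delta$, take $r=|y_1-y|$. Then $|f(y_1)-f(y)|$ is positive and at least $|f(y)|$. This proves (2).
\end{proof}

\begin{Lem}\label{box}
Let $z\in Z(\K)$. There are a ring $R=\C[[t^{1/N}]]$, polynomials $g_m\in F_m$ for the free indices $m$, and series $h_f\in R[[w]]$ in $d$ variables $w=(w_m)$ with the following property. If $x\in\K^n$ and $f(x)\approx f(z)$ for all $f\in P$, then
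\[
\frac{f(x)}{f(z)}=h_f(w)\quad\text{for all }f\in I,\qquad\text{where }w_m=\frac{g_m(x)}{g_m(z)}-1.
\]
\end{Lem}

\begin{proof}
We enlarge $N$ whenever necessary. By induction on $m$ we construct $\xi\in A^m$ with $\xi(0)=(z_1,\dots,z_m)$, where $A=R[[w]][1/t]$ has $d_m$ variables, such that
\begin{enumerate}
\item[(a)] $f(\xi)\in f(z)\bigl(1+(w)R[[w]]\bigr)$ for $f\in F_1\cup\dots\cup F_m$,
\item[(b)] every $x\in\K^m$ with $f(x)\approx f(z)$ for these $f$ is $\xi(w)$ for some $w\in\m^{d_m}$,
\item[(c)] $g_k(\xi)=g_k(z)(1+w_k)$ for the free indices $k\leq m$.
\end{enumerate}
For $m=n$ this proves the lemma, with $h_f=f(\xi)/f(z)$.

Suppose that $\xi$ is given for $m-1$. By (a), it is a morphism $\Spec A\to Z^{m-1}$. By Abhyankar's lemma~\cite[XIII, \S5]{SGA}, the pullback of the cover of roots splits once $N$ is enlarged. So the roots of the polynomials $f(\xi,\cdot)$, $f\in F_m$, are elements $\eta_j\in A$ whose differences are units. Every unit $b$ of $A$ is a power of $t^{1/N}$ times a unit of $R[[w]]$, and thus lies in $b(0)(1+(w)R[[w]])$.

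Number the roots so that $\eta_0(0)$ is nearest to $z_m$, and put $a=z_m-\eta_0(0)$. Then $a\neq0$ exactly when $m$ is free. Define
\[
\xi_m=\eta_0+a(1+v),
\]
with a new variable $v$ that is omitted if $a=0$. Both $|a|$ and $|\eta_0(0)-\eta_j(0)|$ are at most $|z_m-\eta_j(0)|$. Hence
\[
\xi_m-\eta_j\in\bigl(z_m-\eta_j(0)\bigr)\bigl(1+(w,v)R[[w,v]]\bigr)
\]
for all $j$, which gives (a).

Let $x$ be as in (b), with first $m-1$ coordinates $\xi(w)$. The point $y=\eta_0(w)+a$ has distance $|a|$ from the set of roots $\eta_j(w)$, and $f(\xi(w),y)\approx f(x)$ for $f\in F_m$ by (a). By Lemma~\ref{thom}(2) we have $x_m\in y+a\m$, which gives (b).

If $m$ is free, Lemma~\ref{thom}(1) provides $g_m\in F_m$ such that $ag_m'(z)/g_m(z)$ is a unit of $R$. This is the coefficient of $v$ in $w_m:=g_m(\xi,\xi_m)/g_m(z)-1$. So we may replace the variable $v$ by $w_m$ and obtain (c).
\end{proof}

\begin{Prop}\label{schoen}
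If $\Sigma_I$ refines a suitable fan, the closure $V$ of $Z$ in the complex toric variety of $\Sigma_I$ is nonsingular and transverse to all orbits. For each $x\in V$ there are $g_m\in F_m$, one for each free $m$, such that the corresponding coordinates of $\C^I$ map $\Lambda_xV$ isomorphically onto $\C^d$.
\end{Prop}

\begin{proof}
In this proof $\Theta$ and $\T$ are the complex toric variety and its torus. As in~\cite{Tev,HK}, we consider
\[
\mathcal V=\{(u,x)\in\T\times\Theta\mid ux\in V\}\cong\T\times V.
\]
Let $\bar Z$ be the closure of $Z$ in $\PP^{|I|}$. The orbit map $x\mapsto x^{-1}\bar Z$ from $\T$ to the Hilbert scheme extends to $\Theta$ if the fan is fine enough. The induced family is flat over $\Theta$, so it is the closure of its part over $\T$. Its intersection with $\T\times\Theta$ is therefore $\mathcal V$, and $\mathcal V\to\Theta$ is flat.

Given $x\in V$, choose an arc $\Spec R\to V$ with center $x$ and generic point $z\in Z(\K)$. After reparametrization, $R$ is as in Lemma~\ref{box}. The pullback of $\mathcal V$ to this arc is flat over $R$ with generic fiber $z^{-1}Z$. Hence its completed local ring $C$ at $u=1$, $t=0$ is reduced of dimension $d+1$, and $t$ is not a zero divisor in $C$.

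The ring $C[1/t]$ is Jacobson. Its maximal ideals have residue fields finite over $R[1/t]$, and they give points $u\in(1+\m)^I$ with $uz\in Z(\K)$. By Lemma~\ref{box}, the equations $u_f=h_f(w)$, where $w_m=u_{g_m}-1$, hold at all these points. So they hold in $C$. Thus $R[[w]]\to C$ is surjective, and it is bijective by dimension.

It follows that the fiber of $\mathcal V$ over $x$ is nonsingular at $1$, with local coordinates $u_{g_m}$. By flatness, $\mathcal V\to\Theta$ is a smooth morphism at $(1,x)$. This says that $V$ is nonsingular at $x$ and transverse to the orbit of $x$. The tangent space of the fiber is $\Lambda_xV$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{existence}]
If $m$ is free for $I$, the functions $f'/f$, $f\in F_m$, are constant multiples of Laurent monomials on $\T_I$ by (F1). We choose a fan system so fine that for all $I$ Proposition~\ref{schoen} applies, and that for each free $m$ these monomials generate an invertible fractional ideal. Let $X\cap\T_I\neq\emptyset$.

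The variety $V$ is defined over $\R$. So $V(\R)$ is a Nash manifold transverse to the orbits, and $Z(\R)$ is dense in it. By (F3), $Z(\R)$ is bounded and $X\cap\T_I$ is a union of its components. The map $\pi_I\colon V(\R)\to\R^n$ is thus analytic. If it sends a nonempty open subset of a component of $V(\R)$ into $X$, it sends the whole component into $X$, by arc-symmetry along lines in charts. Hence $M_I$ is a union of components of $V(\R)$, and (T1) holds. If $x_0\in\T_I$, then $x_0$ is isolated in $Z(\R)$ and so is a component of $M_I$.

An index $m$ that is free for $J\subseteq I$ is free for $I$, and $g_m\in J$. By Proposition~\ref{schoen}, the rank of $\Lambda_xM_I\to\R^J$ is at least the number of these indices, which is $\dim M_J$. This proves (T2).

Let $\Omega$ be the logarithmic cotangent bundle of $V$. Let $\Omega_m$ be the subsheaf generated by the forms $df/f$ with $f\in I\cap(F_1\cup\dots\cup F_m)$. On $Z$ it is spanned by $dx_1,\dots,dx_m$ and has rank $d_m$. By Proposition~\ref{schoen} these forms have rank at least $d_m$ everywhere. So the $\Omega_m$ are subbundles, and $\Omega_n=\Omega$. The quotient $\Omega_m/\Omega_{m-1}$ is zero unless $m$ is free. In that case $df/f\equiv(f'/f)\,dx_m$ for $f\in F_m$, so the quotient is isomorphic to the fractional ideal generated by the $f'/f$. This is a toric line bundle. Finally, the residue sequence gives
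\[
[T^*V]=[\Omega]-\sum_\rho\bigl(1-[\mathcal O_V(-\Theta_\rho)]\bigr)
\]
in algebraic $K$-theory. Everything is defined over $\R$, and restriction to $M_I$ gives (T3).
\end{proof}

\section{Manifolds over the rationals}\label{sec:rational}

We now collect what is needed to make a single stratum algebraic. The methods are those of Nash, Tognoli and Akbulut--King~\cite[\S2.8]{AK}, adapted to $\Q$ in~\cite{GS,Sav}. We include proofs of the two statements whose precise form matters later. Approximation refers to the $C^\infty$ topology on compact sets.

\begin{Def}
A subset of $\R^N$ is \emph{$\Q$-algebraic} if it is the zero set of polynomials over $\Q$. It is a \emph{$\Q$-manifold} of dimension $d$ if, moreover, it is cut out near each point by $N-d$ polynomials over $\Q$ that vanish on it and have independent differentials. A map is \emph{regular} if its components are quotients of polynomials over $\Q$ with nowhere vanishing denominators. A \emph{$\Q$-structure} on a manifold is a smooth diffeomorphism onto a $\Q$-manifold.
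\end{Def}

Transverse preimages of $\Q$-manifolds under regular maps are $\Q$-manifolds. The Zariski closure over $\Q$ of a $\Q$-manifold is nonsingular at its real points, so its irreducible components have disjoint real loci. Hence $M\setminus A$ is a $\Q$-manifold whenever $A\subseteq M$ are $\Q$-manifolds of the same dimension. By resolution of singularities, the compact $\Q$-manifolds are, up to regular isomorphism, the real loci of nonsingular projective varieties over $\Q$. Identifying a line with the orthogonal projection onto it, we can place each of them in a unit sphere. Toric manifolds and Grassmannians are examples.

A homology class of a compact $\Q$-manifold $Y$ is called \emph{algebraic} if it is a sum of classes $a_*[A]$, with $a\colon A\to Y$ a regular map from a compact $\Q$-manifold. By resolution again, these classes form the image of the Borel--Haefliger cycle map~\cite{BH} on the Chow group of a projective model over $\Q$. They are therefore preserved by intersection products, and by pushforward $f_*$ and pullback $f^!$ under regular maps. They include the duals of the Stiefel--Whitney classes of $Y$.

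\begin{Lem}\label{crossings}
Let $L\subseteq\R^N$ be a finite union of compact $\Q$-manifolds $L_j$ which near each point are coordinate subspaces in a $C^\infty$ chart.
\begin{enumerate}
\item A function on $L$ that is regular on each $L_j$ extends to a regular function on $\R^N$.
\item A $C^\infty$ function on $\R^N$ that is regular on each $L_j$ can be approximated by regular functions that agree with it on $L$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mathcal R$ be the ring of regular functions on $\R^N$ and $\mathfrak a_j$ the ideal of $L_j$. For $a\in\R^N$ the ring $\R[[x-a]]$ is flat over $\mathcal R$, and $\mathfrak a_j$ generates the formal ideal of $L_j$. Taking sums of squares shows that every maximal ideal of $\mathcal R$ is the ideal of a point. By faithful flatness, membership in the image of $\mathcal R\to\bigoplus\mathcal R/\mathfrak a_j$ can thus be tested in the rings $\R[[x-a]]$. There it follows by inclusion and exclusion over coordinate subspaces. This proves (1).

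By flatness, $\mathfrak a=\bigcap\mathfrak a_j$ generates the formal ideal of $L$ at $a$. In the chart, this ideal and the ideal of $C^\infty$ germs vanishing on $L$ are minimally generated by the same monomials. By Nakayama's lemma, $\mathfrak a$ generates the latter ideal too. In (2) we may assume by (1) that the function vanishes on $L$. A partition of unity then writes it as $\sum c_ih_i$ with $h_i\in\mathfrak a$, and we approximate the $c_i$ by polynomials over $\Q$.
\end{proof}

\begin{Prop}\label{tognoli}
Let $S\subseteq\R^N$ be a compact $C^\infty$ manifold and $L\subseteq S$ a union of hypersurfaces in general position, each a $\Q$-manifold. Let $g\colon S\to Y$ be a $C^\infty$ map to a compact $\Q$-manifold, regular on each of these hypersurfaces. Assume that
\begin{enumerate}
\item the stable normal bundle of $S$ is classified by the composite of $g$ with a regular map from $Y$ to a Grassmannian,
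\item $g_*(w\cap[S])$ is algebraic for every monomial $w$ in the Stiefel--Whitney classes of $S$, including $w=1$.
\end{enumerate}
Then, after $N$ is increased, there are a diffeomorphism $\theta$ of $S$ onto a $\Q$-manifold $S'\subseteq\R^N$ and a regular map $g'\colon S'\to Y$ such that $\theta$ and $g'\theta$ are arbitrarily close to the inclusion and to $g$, and agree with them on $L$.
\end{Prop}

\begin{proof}
We first show that $(S,g)$ is bordant to a regular map $a\colon A\to Y$ from a compact $\Q$-manifold; compare~\cite{IS}. The unoriented bordism $\N_*(Y)$ is a free $\N_*$-module on any singular manifolds that represent a basis of $H_*(Y)$~\cite{CF}. The ring $\N_*$ is generated by $\Q$-manifolds~\cite{Mil}. Hence
\[
[S,g]=[A,a]+\sum_jn_j[B_j,b_j],\qquad 0\neq n_j\in\N_*,
\]
with $a$ regular and the classes $b_{j*}[B_j]$ independent modulo algebraic classes. If the sum is not empty, let $e$ be the largest dimension of a $B_j$. Choose a monomial $w$ of degree $\dim S-e$ whose Stiefel--Whitney number $w(n_j)$ is nonzero for some $j$ with $\dim B_j=e$. Then
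\[
g_*(w\cap[S])-a_*(w\cap[A])=\sum_{\dim B_j=e}w(n_j)\,b_{j*}[B_j]
\]
is not algebraic, contrary to (2).

Doubling a bordism gives a closed manifold $W$, a map $G\colon W\to Y$ extending $g$ and $a$, and a function $u$ on $W$ with regular zero set $S\amalg A$. Move $A$ away from $S$ by a rational translation, and extend both embeddings to an embedding $W\subseteq\R^k$, with $k$ large. Using (1) on $S$ and the Gauss map on $A$, we can classify the normal bundle of $W$ by a map $\gamma\colon W\to\Gr$ that is regular on $L\cup A$. Let $E\subseteq\R^l$ be the product of $Y$ with the total space of the universal bundle. Then $(G,\gamma)$ extends to a map $\Gamma$ from a tubular neighborhood of $W$ to $E$, transverse to $Y\times\Gr$ with preimage $W$.

By Lemma~\ref{crossings} there is a regular map $q\colon\R^k\to\R^l$, close to $\Gamma$ near $W$ and equal to it on $L\cup A$. Consider the $\Q$-algebraic set
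\[
Z=\{(x,v)\in\R^k\times\R^l\mid q(x)+v\in Y\times\Gr,\ v\perp T_{q(x)+v}E\}.
\]
Near $W\times0$ these conditions say that $q(x)+v$ is the point of $E$ nearest to $q(x)$ and lies in $Y\times\Gr$. They are transverse there. So they cut out a closed manifold $W'$ that is open in $Z$, close to $W\times0$, and contains $L\cup A$.

Transfer $u$ to $W'$ by normal projection, and extend it to a $C^\infty$ function on $\R^{k+l}$ that equals $1$ on $Z\setminus W'$. Let $W'$ lie in the ball $|y|<r$, with $r$ rational. Approximate $u$ on $|y|\leq2r$ by a regular function vanishing on $L\cup A$. Add $h(y)(|y|/r)^{2m}$, where $h\geq0$ is a polynomial over $\Q$ with zero set $L\cup A$. For large $m$ the resulting function is close to $u$ on $W'$ and positive on $Z\setminus W'$. Its zero set in $Z$ is a $\Q$-manifold $S'\amalg A$, where $S'$ is close to $S$ and contains $L$. Thus $S'$ is a $\Q$-manifold. Normal projection gives $\theta$, and $g'$ is the $Y$-component of $q(x)+v$.
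\end{proof}

\section{Algebraic models of toric towers}\label{sec:models}

In this section we put $\Q$-structures on the pieces of a toric tower without changing the maps that attach them. The next lemma disposes of the bordism obstruction.

\begin{Lem}\label{obstruction}
Let $\Theta\to\Theta'$ be a toric morphism of toric manifolds that is surjective on lattices. Let $B$ be a compact connected $\Q$-manifold with a regular map $B\to\Theta'$ transverse to all orbits, and put $Y=B\times_{\Theta'}\Theta$. Let $S$ be a closed manifold with $\dim S\geq\dim B$, and let $g=(r,\varphi)\colon S\to Y$ be a $C^\infty$ map with $\varphi$ transverse to all orbits. Assume that each $S_\tau=\varphi^{-1}(\Theta_\tau)$, $\tau\neq0$, has a $\Q$-structure for which $g|_{S_\tau}$ is regular.

Then $g_*(\varphi^*c\cap[S])$ is algebraic for every polynomial $c$ in the Stiefel--Whitney classes of toric line bundles on $\Theta$.
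\end{Lem}

\begin{proof}
Transversality to the orbits makes all fiber products in the statement and in this proof transverse. The Chow ring of a toric variety is spanned by orbit closures~\cite[\S5.1]{Ful}. So if $c$ is homogeneous of positive degree, $\varphi^*c\cap[S]$ is a sum of classes $[S_\tau]$ with $\tau\neq0$. It remains to treat $g_*[S]$.

Splitting the lattices, we see that $\Theta$ is birational over $\Theta'$ to $\Gamma_0=\Theta'\times(\R\PP^1)^k$. By~\cite[\S2]{DP} there is a sequence $\Gamma_s\to\dots\to\Gamma_0$ of blow-ups along orbit closures of codimension two such that $\Gamma_s\to\Theta$ is a morphism. Put $Y_i=B\times_{\Theta'}\Gamma_i$ and $\tilde S=S\times_\Theta\Gamma_s$. The maps $Y_i\to\Gamma_i$ and $\tilde S\to\Gamma_s$ are transverse to all orbits. Let $g_i\colon\tilde S\to Y_i$ be the induced map and $\alpha_i=g_{i*}[\tilde S]$. Since $\tilde S\to S$ has degree one, it suffices to show that $\alpha_s$ is algebraic.

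A toric hypersurface $\Delta$ of $\Gamma_s$ maps into some $\Theta_\tau$ with $\tau\neq0$, which we take minimal. Its preimage $D=S_\tau\times_{\Theta_\tau}\Delta$ in $\tilde S$ is a $\Q$-manifold on which all $g_i$ are regular.

The K\"unneth components of $\alpha_0$ are obtained by capping $[\tilde S]$ with a product of classes pulled back from the factors $\R\PP^1$, and pushing forward to $B$. Each of these classes is dual to a sum of hypersurfaces $D$. So a nonempty product gives an algebraic class. The empty product gives $r_*[S]$, which is $0$ or $[B]$ because $\dim S\geq\dim B$. Hence $\alpha_0$ is algebraic.

Suppose that $\alpha_i$ is algebraic. The map $\pi\colon Y_{i+1}\to Y_i$ is the blow-up along a $\Q$-manifold $C$ of codimension two. Let $j\colon E\to Y_{i+1}$ be the exceptional hypersurface and $\pi_E\colon E\to C$ its projection. The divisor $E$ pulls back to a combination $\sum m_DD$ on $\tilde S$. Therefore $j^!\alpha_{i+1}=\sum m_D\,g_{i+1*}[D]$ is algebraic in $E$. The class $\alpha'=\alpha_{i+1}-\pi^!\alpha_i$ lies in the kernel of $\pi_*$, so the blow-up formula gives
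\[
\alpha'=j_*\pi_E^!\beta\qquad\text{with}\qquad\beta=\pi_{E*}j^!\alpha'\in H_*(C).
\]
Thus $\beta$, $\alpha'$ and $\alpha_{i+1}$ are algebraic.
\end{proof}

Now let $X$ be a toric tower. We will use that a function on a union of strata of $M_I$, smooth on each of them, extends smoothly to $M_I$. Locally this is inclusion and exclusion. Globally it follows from a partition of unity or, in the Nash case, from the extension theorem for compact Nash manifolds~\cite{CRS}. A positive function has a positive extension: extend its square root, square the result, and add the square of an equation of the union.

\begin{Prop}\label{structures}
There are smooth maps $u_I\colon M_I\to\R_{>0}^I$ and $\Q$-structures on the $M_I$ with the following properties, for all $\rho$ and $J=J(\rho)$.
\begin{enumerate}
\item[(A)] On $M_I\cap\Theta_\rho$, the $J$-components of $u_I$ are given by $u_Jp_{IJ}$.
\item[(B)] All strata are $\Q$-manifolds. The maps $p_{IJ}\colon M_I\cap\Theta_\rho\to M_J$ and $\varphi_I\colon M_I\to\Theta_I$, $x\mapsto u_I(x)\cdot x$, are regular.
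\end{enumerate}
\end{Prop}

\begin{proof}
For any choice of $u_I$, the map $\varphi_I$ keeps each point in its orbit and is transverse to all orbits. We use induction on $|I|$. For $i\in I$, condition (A) prescribes the $i$-th component of $u_I$ on the hypersurfaces with $i\in J(\rho)$. These prescriptions agree on intersections, by Lemma~\ref{nested} and by (A) for smaller sets. So we can choose $u_I$ satisfying (A). We also choose a $C^\infty$ embedding $e\colon M_I\to\R^N$.

Let $S\subseteq M_I\cap\Theta_\sigma$ be a stratum, with $J$, $\sigma'$, $B$ and $K$ as in Lemma~\ref{submersion}. We have the $\Q$-manifold
\[
Y=\{(b,y)\in B\times\Theta_\sigma\mid\varphi_J(b)=p(y)\},
\]
which for $\sigma=0$ is just $\Theta_I$. By (A), $g=(p,\varphi_I)$ maps $S$ to $Y$. We treat the strata in order of increasing dimension. At each step we change $e$ and $u_I$ so that $e|_S$ becomes a $\Q$-structure for which $g$ is regular. We preserve (A) and change nothing on the strata treated before. When all strata have been treated, (B) holds.

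\emph{Step 1: Approximation.}
The map $g$ is regular on each stratum $S_1\subseteq\partial S$. For $\varphi_I$ this is known. Let $J_1\supseteq J$ be the index set belonging to $S_1$, so that $p_{IJ_1}$ is regular on $S_1$. If $J_1\neq J$ and $\sigma\neq0$, Lemma~\ref{nested} shows that $p_{IJ_1}(S_1)$ lies in a hypersurface of $M_{J_1}$ on which $p_{J_1J}$ is regular. So $p_{IJ}$ is regular on $S_1$ in all cases.

The normal bundle of $S$ in $M_I$ is a sum of toric line bundles, and $\varphi_I$ is homotopic to the inclusion. By (T3), $TS$ is thus stably the pullback under $\varphi_I$ of an integer combination of toric line bundles. Each such line bundle is the image of a regular projection in a trivial bundle. This gives hypothesis (1) of Proposition~\ref{tognoli}. Hypothesis (2) follows from Lemma~\ref{obstruction} for $\Theta_\sigma\to\Theta_{\sigma'}$, since $\dim S\geq\dim B$.

We obtain a diffeomorphism $\theta\colon S\to S'$ onto a $\Q$-manifold and a regular map $g'\colon S'\to Y$. The maps $\theta$ and $g'\theta$ are close to $e|_S$ and $g$ and agree with them on $\partial S$. In the Nash case we can take $\theta$ to be Nash. To do so, extend $\theta|_{\partial S}$ to a Nash map $\theta_0\colon S\to\R^N$ and write $\theta=\theta_0+\sum c_ih_i$, where the $h_i$ are Nash generators of the ideal of $\partial S$. Then approximate the $c_i$ by polynomials and retract to $S'$.

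\emph{Step 2: Restoring the attaching map.}
The map $y\mapsto(p(y),u_J(p(y))\cdot y)$ is a $K$-equivariant diffeomorphism $Y_S\to Y$. By (A) it takes $k(x)\cdot x$ to $g(x)$, where $k(x)\in K$ consists of the components of $u_I(x)$ outside $J$. So Lemma~\ref{submersion} shows that
\[
\Psi\colon S\times K\to Y,\qquad(x,k)\mapsto k\cdot g(x),
\]
is a submersion. Let $(\psi(x),\kappa_0(x))$ be the point of $\Psi^{-1}(g'\theta(x))$ nearest to $(x,1)$, for a fixed smooth embedding of $S\times K$ in Euclidean space. If the approximation is close enough, this point depends smoothly on $x$, and $\psi$ is a diffeomorphism close to the identity. On $\partial S$ the point is $(x,1)$. Putting $e'=\theta\psi^{-1}$ and $\kappa=\kappa_0\psi^{-1}$, we get
\[
g'e'=\kappa\cdot g=(p,\kappa\cdot\varphi_I),
\]
with $e'=e$ and $\kappa=1$ on $\partial S$.

\emph{Step 3: Extension.}
Let $L$ be the union of the $M_I\cap\Theta_\rho$ with $\rho\not\subseteq\sigma$ and of the components of $M_I\cap\Theta_\sigma$ other than $S$. It contains all strata treated before, and $L\cap S=\partial S$. Extend $\kappa$ to a smooth map $M_I\to K$ equal to $1$ on $L$, and replace $u_I$ by $\kappa u_I$. This preserves (A), since $J(\rho)\subseteq J$ for $\rho\subseteq\sigma$. Extend $e'-e$ to a small $C^\infty$ map on $M_I$ that vanishes on $L$, using a cutoff function and a tubular retraction onto $S$ that preserves the other hypersurfaces. Adding it to $e$ gives an embedding that restricts to $e'$. The new map $g$ is $g'e'$, which is regular for this $\Q$-structure.
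\end{proof}

It remains to glue the pieces. We use the blowing down construction of~\cite[\S2.6]{AK}.

\begin{Thm}\label{realization}
Every toric tower $X$ is homeomorphic to a $\Q$-algebraic set. For a Nash tower the homeomorphism is semialgebraic. It takes each point that is a component of some $M_I$ to a $\Q$-algebraic subset.
\end{Thm}

\begin{proof}
Order the subsets of $P$ linearly, compatibly with inclusion. Let $X'$ be the union of the $X\cap\T_J$ for $J$ before $I$; it is compact. Suppose that $h\colon X'\to\R^m$ is a homeomorphism onto the zero set of a polynomial $a$ over $\Q$, and that $h\pi_J$ is regular on $M_J$ for these $J$. By (B) and Lemma~\ref{crossings}, the map $h\pi_I|_{\partial M_I}$ extends to a regular map $H\colon M_I\to\R^m$. After adding an equation of $\partial M_I$ as a further coordinate, we may assume that $aH$ vanishes only on $\partial M_I$.

Place $M_I$ in a unit sphere. Adding $(|x|^2-1)^{2k}$, for large $k$, to a sum of squares of equations, we find a polynomial $Q(y,x)$ over $\Q$ with zero set $\{(H(x),x)\mid x\in M_I\}$ and with leading form $|x|^{4k}$ in $x$. The polynomial $a(y)^{4k}Q(y,z/a(y))$ equals $|z|^{4k}$ where $a(y)=0$. So its zero set is
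\[
\bigl(h(X')\times0\bigr)\cup\bigl\{\bigl(H(x),a(H(x))\,x\bigr)\mid x\in M_I\bigr\}.
\]
The regular map $x\mapsto(H(x),a(H(x))x)$ equals $(h\pi_I,0)$ on $\partial M_I$. It maps $M_I\setminus\partial M_I$ bijectively onto the complement of $h(X')\times0$. Hence it extends $h$ to a continuous bijection from the compact space $X'\cup\pi_I(M_I)$ onto this set. This completes the induction, and in the Nash case all maps are semialgebraic.

A component of $M_I$ that is a point is a $\Q$-manifold. So its image is the only real solution of a system of equations and inequations over $\Q$. Its coordinates are algebraic and it has no other real conjugate, so it is $\Q$-algebraic.
\end{proof}

Combining this with Section~\ref{sec:existence}, we reach our main result.

\begin{Thm}\label{main}
Every compact arc-symmetric semialgebraic set, and every real algebraic set, is semialgebraically homeomorphic to a $\Q$-algebraic set.
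\end{Thm}

\begin{proof}
The compact case follows from Theorems~\ref{existence} and~\ref{realization}. If $X\subseteq\R^n$ is algebraic, then $X\cup\{\infty\}$ is an algebraic subset of $S^n$. Apply both theorems with $x_0=\infty$. We obtain a $\Q$-algebraic model $Y$ in which $\infty$ is the zero set of a polynomial $b$ over $\Q$. Then $\{(y,s)\in Y\times\R\mid sb(y)=1\}$ is a model of $X$.
\end{proof}

By~\cite[\S2]{GT}, a compact Nash set is semialgebraically homeomorphic to an algebraic set if and only if it is asymmetric Nash cobordant to a point. So their conjecture holds in its bordism form as well.

\begin{Cor}
Every compact Nash set is asymmetric Nash cobordant to a point.
\end{Cor}

\section{Algebraic models of analytic sets}\label{sec:analytic}

To extend Theorem~\ref{main} to analytic sets, we deform such a set together with resolutions of its strata. The idea of deducing Whitney's conditions from a simultaneous resolution is Teissier's~\cite{Tei}.

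\begin{Prop}\label{analytic}
Every compact real analytic set $X$ is homeomorphic to a compact Nash set.
\end{Prop}

\begin{proof}
Regard $X\subseteq\R^n$ as a subset of $S^n$, and let $A$ be the ring of analytic functions on $S^n$. The equations of $X$ define a coherent ideal sheaf on $S^n$. By Cartan's Theorem~A, $X$ is the zero set of some $f\in A$. The ring $A$ is noetherian, regular and excellent. Its maximal ideals are the points of $S^n$, and the homomorphism from the ring $\R[S^n]$ of polynomial functions to $A$ is regular; see~\cite[VIII.4]{ABR} and~\cite{CRS}. By Popescu's theorem~\cite{Pop}, $A$ is a filtered colimit of smooth $\R[S^n]$-algebras of finite type.

\emph{Step 1: Stratification.}
We partition $\Spec A$ into irreducible regular subschemes $Z_1,Z_2,\dots$, each open in the complement of the earlier ones. To construct $Z_\beta$, choose an irreducible component $\bar Z_\beta$ of this complement and a projective resolution $W_{\beta\beta}\to\bar Z_\beta$. For each $\alpha<\beta$ with $\bar Z_\beta\subseteq\bar Z_\alpha$, choose a projective resolution $\rho_{\alpha\beta}\colon W_{\alpha\beta}\to\bar Z_\alpha$ that is an isomorphism over $Z_\alpha$ and turns the ideal of $\bar Z_\beta$ into the ideal of a divisor $E_{\alpha\beta}$ with simple normal crossing support~\cite{Tem}. Then take $Z_\beta$ to be a dense open subset of $\bar Z_\beta$, so small that
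\begin{itemize}
\item it is contained in or disjoint from each of $\{f=0\}$ and $\bar Z_\alpha$, $\alpha<\beta$,
\item $W_{\beta\beta}\to\bar Z_\beta$ is an isomorphism over it,
\item all intersections of components of the $E_{\alpha\beta}$ are smooth over it.
\end{itemize}
The last condition holds by generic smoothness. The process ends because $A$ is noetherian. Each $W_{\alpha\beta}$ is a regular subscheme of some $\PP^N_A$. On the members of a finite affine cover it is cut out by as many equations as its codimension, and each component of $E_{\alpha\beta}$ by one more.

\emph{Step 2: Deformation.}
All these data are of finite presentation. By~\cite[\S8 and 17.7.8]{EGA}, they come by base change from one of the smooth $\R[S^n]$-algebras $B$. We can arrange that the partition, the inclusions, the equalities of ideals, the isomorphisms, the smoothness of morphisms and the local equations above persist over $B$. The real points of $\Spec B$ form a Nash manifold $U\subseteq S^n\times\R^k$, submersive over $S^n$, and $B\to A$ is an analytic section $s_0$ of $U$.

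Approximate $s_0$ by a polynomial section of $S^n\times\R^k$, and apply the fiberwise nearest point projection onto $U$ to the linear homotopy. This gives an analytic family of sections $s_\tau$, $-1<\tau<2$, all close to $s_0$, with $s_1$ Nash. We pull everything back to $S^n\times(-1,2)$ and denote the resulting real analytic spaces by script letters.

At $\tau=0$, the local equations of $\mathcal W_{\alpha\beta}$ and of the components of $\mathcal E_{\alpha\beta}$ through a point have independent differentials along $\R\PP^N\times S^n$. By compactness this holds for all $\tau$ if the approximation is close enough. So $\mathcal W_{\alpha\beta}$ is a manifold, submersive over $(-1,2)$, and $\mathcal E_{\alpha\beta}$ has normal crossings. Being isomorphic to an open part of $\mathcal W_{\beta\beta}$, each $\mathcal Z_\beta$ is also a manifold submersive over $(-1,2)$. The intersections of components of $\mathcal E_{\alpha\beta}$ are submersive over $\mathcal Z_\beta$, by base change.

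\emph{Step 3: Whitney's conditions.}
Let $x\in\mathcal Z_\beta$ lie in the closure of another stratum $\mathcal Z_\alpha$. Then $\rho=\rho_{\alpha\beta}$ is defined. Choose coordinates $(a,z)$ at $x$ in which $\mathcal Z_\beta$ is given by $z=0$. At each point of $\rho^{-1}(x)$, the functions $a_j\rho$ and the equations of the components of $\mathcal E_{\alpha\beta}$ through it are part of a coordinate system. The coordinate vector fields $\partial/\partial a_j$ preserve the monomial ideal generated by the components of $z\rho$. So $|\partial(z\rho)/\partial a_j|\leq C|z\rho|$ near that point.

The map $\rho$ is proper and an isomorphism over $\mathcal Z_\alpha$. Hence at every point of $\mathcal Z_\alpha$ near $x$, the tangent space of $\mathcal Z_\alpha$ contains vectors $\partial/\partial a_j+O(|z|)$ for all $j$, with a uniform constant. This is Verdier's condition $(w)$, which implies Whitney's conditions for semianalytic strata~\cite[1.5]{Ver}.

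By Thom's first isotopy lemma~\cite[II.5.2]{GWPL}, the stratification is topologically trivial over $(-1,2)$. The zero set of $f$ is a union of strata. Its fiber at $\tau=0$ is $X$, and its fiber at $\tau=1$ is the zero set of the Nash function $fs_1$ on $S^n$.
\end{proof}

We can now state the characterization announced in the introduction.

\begin{Thm}
For a compact space $X$ the following are equivalent.
\begin{enumerate}
\item $X$ is homeomorphic to a $\Q$-algebraic set.
\item $X$ is homeomorphic to a real algebraic set.
\item $X$ is homeomorphic to a real analytic set.
\item $X$ is homeomorphic to an arc-symmetric semialgebraic set.
\item $X$ is homeomorphic to a $C^\infty$ toric tower.
\end{enumerate}
\end{Thm}

\begin{proof}
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are clear. Proposition~\ref{analytic} gives $(3)\Rightarrow(4)$, Theorem~\ref{existence} gives $(4)\Rightarrow(5)$, and Theorem~\ref{realization} gives $(5)\Rightarrow(1)$.
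\end{proof}

\begin{thebibliography}{GWPL76}

\bibitem[ABR96]{ABR} C.~Andradas, L.~Br\"ocker and J.~M. Ruiz, \emph{Constructible sets in real geometry}, Springer, 1996.

\bibitem[ABT79]{ABT} F.~Acquistapace, F.~Broglia and A.~Tognoli, \emph{An embedding theorem for real analytic spaces}, Ann. Scuola Norm. Sup. Pisa (4) 6 (1979).

\bibitem[AK92]{AK} S.~Akbulut and H.~King, \emph{Topology of real algebraic sets}, MSRI Publ. 25, Springer, 1992.

\bibitem[Akb06]{Akb} S.~Akbulut, \emph{Real algebraic structures}, arXiv:math/0601105.

\bibitem[Aki75]{Akin} E.~Akin, \emph{Stiefel--Whitney homology classes and bordism}, Trans. Amer. Math. Soc. 205 (1975).

\bibitem[BCR98]{BCR} J.~Bochnak, M.~Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BD84]{BD} R.~Benedetti and M.~Ded\`o, \emph{Counterexamples to representing homology classes by real algebraic subvarieties up to homeomorphism}, Compositio Math. 53 (1984).

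\bibitem[BH61]{BH} A.~Borel and A.~Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France 89 (1961).

\bibitem[CF64]{CF} P.~E. Conner and E.~E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem[CRS95]{CRS} M.~Coste, J.~M. Ruiz and M.~Shiota, \emph{Approximation in compact Nash manifolds}, Amer. J. Math. 117 (1995).

\bibitem[DP85]{DP} C.~De~Concini and C.~Procesi, \emph{Complete symmetric varieties II}, Adv. Stud. Pure Math. 6 (1985).

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV}, parts 3 and 4, Publ. Math. IH\'ES 28 (1966) and 32 (1967).

\bibitem[Ful93]{Ful} W.~Fulton, \emph{Introduction to toric varieties}, Princeton Univ. Press, 1993.

\bibitem[GS23]{GS} R.~Ghiloni and E.~Savi, \emph{The Nash--Tognoli theorem over the rationals and its version for isolated singularities}, arXiv:2302.04142.

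\bibitem[GT17]{GT} R.~Ghiloni and A.~Tancredi, \emph{Algebraicity of Nash sets and of their asymmetric cobordism}, J. Eur. Math. Soc. 19 (2017).

\bibitem[GWPL76]{GWPL} C.~G. Gibson, K.~Wirthm\"uller, A.~A. du~Plessis and E.~J.~N. Looijenga, \emph{Topological stability of smooth mappings}, Lecture Notes in Math. 552, Springer, 1976.

\bibitem[HK12]{HK} D.~Helm and E.~Katz, \emph{Monodromy filtrations and the topology of tropical varieties}, Canad. J. Math. 64 (2012).

\bibitem[IS88]{IS} F.~Ischebeck and H.-W. Sch\"ulting, \emph{Rational and homological equivalence for real cycles}, Invent. Math. 94 (1988).

\bibitem[Kur88]{Kur} K.~Kurdyka, \emph{Ensembles semi-alg\'ebriques sym\'etriques par arcs}, Math. Ann. 282 (1988).

\bibitem[Mil65]{Mil} J.~Milnor, \emph{On the Stiefel--Whitney numbers of complex manifolds and of spin manifolds}, Topology 3 (1965).

\bibitem[Mos84]{Mos} T.~Mostowski, \emph{Topological equivalence between analytic and algebraic sets}, Bull. Polish Acad. Sci. Math. 32 (1984).

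\bibitem[MP02]{MP} C.~McCrory and A.~Parusi\'nski, \emph{Algebraically constructible functions: real algebra and topology}, arXiv:math/0202086.

\bibitem[Par21]{Par} A.~Parusi\'nski, \emph{Algebro-geometric equisingularity of Zariski}, in: Handbook of geometry and topology of singularities II, Springer, 2021.

\bibitem[Pop86]{Pop} D.~Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986).

\bibitem[PR20]{PR} A.~Parusi\'nski and G.~Rond, \emph{Algebraic varieties are homeomorphic to varieties defined over number fields}, Comment. Math. Helv. 95 (2020).

\bibitem[Sav23]{Sav} E.~Savi, \emph{A relative Nash--Tognoli theorem over $\Q$ and application to the $\Q$-algebraicity problem}, arXiv:2302.04673.

\bibitem[SGA1]{SGA} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Sul71]{Sul} D.~Sullivan, \emph{Combinatorial invariants of analytic spaces}, in: Lecture Notes in Math. 192, Springer, 1971.

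\bibitem[Tei80]{Tei} B.~Teissier, \emph{R\'esolution simultan\'ee II}, in: Lecture Notes in Math. 777, Springer, 1980.

\bibitem[Tem08]{Tem} M.~Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. 219 (2008).

\bibitem[Tev07]{Tev} J.~Tevelev, \emph{Compactifications of subvarieties of tori}, Amer. J. Math. 129 (2007).

\bibitem[Ver76]{Ver} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).

\bibitem[Web06]{Web} J.~Weber, \emph{Euler homology}, arXiv:math/0606558.

\end{thebibliography}

\end{document}
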